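\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title[Yamabe invariants and K\"ahler--Einstein orbifolds]
{Yamabe invariants of four-manifolds built from K\"ahler--Einstein orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a K\"ahler--Einstein surface of positive scalar curvature, and let
$G$ be a finite group of holomorphic isometries with isolated fixed points and
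$b_2(X/G)=1$. Cutting out the singular points of $X/G$ and doubling gives a
smooth closed oriented $4$-manifold. We prove that its Yamabe invariant equals
$4\pi\sqrt{2c_1^2(X)/|G|}$, provided that the lengths of the orbits of $G$ have
a common divisor larger than one. The same formula holds for a class of
non-orientable manifolds. In particular, every number $8\pi/\sqrt j$,
$j=1,2,\dots$, is the Yamabe invariant of a closed $4$-manifold. The upper
bound comes from an integrality obstruction to the invertibility of a
spin$^c$ Dirac operator on the universal cover.
\end{abstract}
\maketitle

\noindent{\bf Mathematics Classification:}
53C21 (Primary), 53C27, 58J20 (Secondary)

\section{Introduction}

Computing the Yamabe invariant of a given manifold is an old problem, and it is
particularly hard when the answer is positive. Let $(M,g)$ be a closed
connected Riemannian manifold of dimension $n\geq3$, with conformal Laplacian
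$L_g=\frac{4(n-1)}{n-2}\Delta_g+\Scal_g$. The Yamabe constant of $g$ and the
Yamabe invariant of $M$ \cite{kobayashi,schoen89} are
$$Y(M,g)=\inf_{u\neq0}\frac{\int_M uL_gu\,dv_g}{\|u\|_{2n/(n-2)}^2},
\qquad \sigma(M)=\sup_gY(M,g).$$

The infimum is attained, by the work of Yamabe, Trudinger, Aubin and Schoen
(see \cite{leeparker}). The decisive step is the inequality
$Y(M,g)<\sigma(S^n)$ for manifolds not conformal to the round sphere, which in
low dimensions rests on the positive mass theorem \cite{schoen84}. For spin
manifolds, Ammann and Humbert \cite{ammannhumbert} derived the positivity of
the mass from three facts: the invertibility of the Dirac operator, its
conformal covariance, and the Schr\"odinger--Lichnerowicz formula. The strict
inequality concerns one conformal class at a time, and it can be lost in the
supremum; for instance $\sigma(S^1\times S^{n-1})=\sigma(S^n)$
\cite{kobayashi,schoen89}. To determine $\sigma(M)$ one needs a sharp bound
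which is uniform in the metric.

Few such bounds are known. In dimension $3$, Bray and Neves \cite{brayneves}
computed $\sigma(\mathbb{RP}^3)$, and Akutagawa and Neves \cite{akutagawaneves}
treated related connected sums. Recent preprints of Loren \cite{loren} and of
Mazurowski, Wang, Yao and Zhou \cite{mwyz} treat spherical space forms and
lens spaces by means of Poincar\'e--Einstein fillings. In dimension $4$,
Seiberg--Witten theory yields many negative values \cite{lebrun99}. In
contrast, we know of only two positive values in the literature. They are
$\sigma(S^4)=8\sqrt6\,\pi$ and $\sigma(\CP^2)=12\sqrt2\,\pi$. The second is due
to LeBrun \cite{lebrun97}, and Gursky and LeBrun \cite{gurskylebrun} gave
another proof using a spin$^c$ Dirac operator. Akutagawa and Botvinnik
\cite{akutagawabotvinnik} extended that method to orbifolds.

In this article we compute the Yamabe invariants of an infinite family of
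smooth closed $4$-manifolds. Let $X$ be a K\"ahler--Einstein surface of
positive scalar curvature. Let $G$ be a finite group of holomorphic isometries
with isolated fixed points and $b_2(X/G)=1$. We cut out the singular points of
$X/G$ and let $M$ be the double of what remains. If the lengths of the orbits
of $G$ have a common divisor larger than one, then we prove
(Theorem~\ref{thm.or}) that
$$\sigma(M)=4\pi\sqrt{\frac{2\,c_1^2(X)}{|G|}}.$$
Thus the Yamabe invariant of the smooth manifold $M$ is the normalized total
scalar curvature of the K\"ahler--Einstein orbifold $X/G$. With
$X=S^2\times S^2$ we obtain, for every integer $j\geq1$, a closed oriented
$4$-manifold with Yamabe invariant $4\pi\sqrt{2/j}$. So the Yamabe invariant
takes infinitely many positive values in dimension $4$, and they accumulate
at~$0$.

The lower bound is a variant of Kobayashi's gluing argument \cite{kobayashi}.
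For the upper bound we use the estimate of Gursky and LeBrun, which bounds
$Y(M,g)$ by the self-dual part of a cohomology class whenever the associated
Dirac operator has a positive harmonic spinor. Their argument does not apply
as it stands. Our manifolds have $b^+=b^-=1$, so the self-dual part of a class
depends on the metric. We therefore use two classes of square zero, one of
which is short for any given metric. The price is that the Atiyah--Singer index
vanishes. To replace it we pass to the universal cover, which is a connected
sum of copies of $X$ along a tree. If the Dirac operator is invertible there,
then each neck carries an integer, and the integers around one copy of $X$ add
up to $-1$. This contradicts the symmetry under $G$. The integers are defined
through the relative index theorem of Gromov and Lawson \cite{gromovlawson}.
For related index theory on infinite connected sums, see Whyte \cite{whyte}.

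In the last section we adapt the proof to non-orientable manifolds. This gives
all the values $8\pi/\sqrt j$. It also shows that the Yamabe invariant of
$\CP^2$ does not change when non-orientable handles are attached. The method
depends on the necks, and it says nothing about simply connected manifolds
such as $S^2\times S^2$.

\section{The orientable case}\label{sec.or}

From now on the dimension is $4$, and we write
$$E_g(u)=\int\big(6|du|^2+\Scal_g u^2\big)\,dv_g,
\qquad\text{so that}\qquad Y(M,g)=\inf_u\frac{E_g(u)}{\|u\|_4^2}.$$

Let $(X,h)$ be a closed connected K\"ahler--Einstein surface with $\Scal_h>0$.
We recall some standard facts \cite{besse}. The manifold $X$ is simply
connected, and $c_1^2(X)\leq9$. The Dirac operator of its canonical spin$^c$
structure has index $\chi(X,\mathcal O_X)=1$. By Obata's theorem \cite{obata},
$h$ is a Yamabe minimizer, so that
$$Y(X,h)=\Scal_h\,\vol(X,h)^{1/2}=4\pi\sqrt{2c_1^2(X)}.$$
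Let $G$ be a finite group of holomorphic isometries of $X$. We assume
throughout that
\begin{enumerate}[(i)]
\item every element of $G\setminus\{1\}$ has only finitely many fixed points,
\item $H^2(X;\R)^G$ is spanned by $c_1(X)$.
\end{enumerate}
We set
$$d=\frac{c_1^2(X)}{|G|},\qquad \Lambda=4\pi\sqrt{2d}.$$

Fix a non-empty finite $G$-invariant set $\Sigma\subset X$ which contains all
points with non-trivial stabilizer. Let $X^\circ$ be the complement of small
open balls of equal radius around the points of $\Sigma$. We identify the
boundary sphere $S_x$ around $x\in\Sigma$ with the unit sphere of $T_xX$. The
group $G$ acts freely on $X^\circ$, and
$$Z=X^\circ/G$$
is a compact oriented manifold. Its boundary has one component
$[S_x]\cong S_x/G_x$ for each orbit in $\Sigma$, and we give $\partial Z$ the
metric of curvature~$1$.

Let $\tau$ be an orientation preserving isometry of $\partial Z$. We take two
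copies $Z_+$ and $Z_-$ of $Z$, and identify $y\in\partial Z_+$ with
$\tau(y)\in\partial Z_-$. The result is a closed manifold
$$N=Z_+\cup_\tau Z_-.$$
It is oriented so that $Z_+$ has the complex orientation and $Z_-$ the
opposite one. For $\tau=\mathrm{id}$ it is the double of $Z$.

\begin{lemma}\label{lem.lower}
We have $\sigma(N)\geq\Lambda$.
\end{lemma}

\begin{proof}
In normal coordinates at a point of $\Sigma$, the metric $h$ differs from the
Euclidean metric by terms of second order. Using a radial cut-off function we
obtain $G$-invariant metrics $h_r$ which are Euclidean within distance $r$ of
$\Sigma$ and equal to $h$ beyond distance $2r$. As $r\to0$ they converge
uniformly to $h$ and stay bounded in $C^2$. Hence $\Scal_{h_r}\to\Scal_h$ in
$L^2$. As $\Scal_h>0$, H\"older's inequality gives
$$E_{h_r}(u)\geq(1-o(1))E_h(u)-o(1)\|u\|_4^2$$
uniformly in $u$. Given $\varepsilon\in(0,1)$, we can thus fix $r$ with
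$Y(X,h_r)\geq(1-\varepsilon)Y(X,h)$.

A $G$-invariant conformal change turns the flat punctured balls into half
cylinders. In this way $(X\setminus\Sigma)/G$ becomes
$Z_\infty=Z\cup(\partial Z\times[0,\infty))$, with the product metric on the
ends. Lifting a function to a cover of degree $m$ multiplies
$E(u)/\|u\|_4^2$ by $\sqrt m$. By conformal invariance we get
\begin{equation}\label{sob}
E(u)\geq(1-\varepsilon)\Lambda\,\|u\|_4^2
\qquad\text{for all }u\in C_c^\infty(Z_\infty).
\end{equation}

Define a metric $g_\ell$ on $N$ by inserting the neck
$\partial Z\times[-\ell,\ell]$ between $Z_+$ and $Z_-$. It is attached to $Z_+$
by the identity at $-\ell$ and to $Z_-$ by $\tau$ at $\ell$. Choose smooth
functions with $\chi_1^2+\chi_2^2=1$ and $|d\chi_i|\leq C/\ell$, such that
$\chi_1=1$ near $Z_+$ and $\chi_2=1$ near $Z_-$. For $u\in C^\infty(N)$,
inequality \eqref{sob} applies to both $\chi_1u$ and $\chi_2u$. The triangle
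inequality in $L^2$ gives $\|u\|_4^2\leq\|\chi_1u\|_4^2+\|\chi_2u\|_4^2$, and
the neck has volume $O(\ell)$. Therefore
\begin{equation}\label{ims}
E_{g_\ell}(u)=\sum_iE_{g_\ell}(\chi_iu)-6\sum_i\int|d\chi_i|^2u^2
\geq\big((1-\varepsilon)\Lambda-C'\ell^{-3/2}\big)\|u\|_4^2.
\end{equation}
We let $\ell\to\infty$ and then $\varepsilon\to0$.
\end{proof}

We turn to the upper bound. By (ii), the space $H^2(Z;\R)=H^2(X;\R)^G$ is
spanned by the class $c$ corresponding to $c_1(X)$. The components of
$\partial Z$ are rational homology spheres. Hence
$H^2(N;\R)=H^2(Z_+;\R)\oplus H^2(Z_-;\R)$, and the intersection form in the
basis $(c,0)$, $(0,c)$ is $\mathrm{diag}(d,-d)$. We consider the classes
$$c_+=(c,c),\qquad c_-=(c,-c),\qquad\text{with}\quad
c_+^2=c_-^2=0,\quad c_+\cdot c_-=2d.$$
The self-dual and anti-self-dual parts of a $2$-form $\alpha$ are denoted by
$\alpha^+$ and $\alpha^-$.

\begin{lemma}\label{lem.short}
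For every metric $g$ on $N$, one of the classes $c_+$, $c_-$ has a harmonic
representative $\alpha$ with $\|\alpha^+\|_2^2=\|\alpha^-\|_2^2\leq d$.
\end{lemma}

\begin{proof}
We have $b^+(N)=b^-(N)=1$. Let $\omega^+$ and $\omega^-$ be a self-dual and an
anti-self-dual harmonic form of $L^2$-norm one. The classes $c_+$ and $c_-$ are
linearly independent and have square zero. After changing the sign of
$\omega^-$ if necessary, they are represented by $a(\omega^++\omega^-)$ and
$b(\omega^+-\omega^-)$ with $a,b\in\R$. Then $2ab=c_+\cdot c_-=2d$, so
$a^2\leq d$ or $b^2\leq d$.
\end{proof}

Next we describe the universal cover $U$ of $N$. Start with a copy $B$ of
$X^\circ$ lying over $Z_+$. Each boundary sphere of $B$ is the universal cover
of a component of $\partial Z_+$. Using a lift of $\tau$, we attach to it a new
copy of $X^\circ$ lying over $Z_-$. To each remaining boundary sphere we attach
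a new copy lying over $Z_+$, and so on. The resulting manifold covers $N$ and
is simply connected, so it is $U$. We call the copies of $X^\circ$
\emph{blocks}. They are the vertices of a tree of valence $|\Sigma|$. The
action of $G$ on $B=X^\circ$ extends to an action on $U$ by deck
transformations. Each sphere $S_x\subset\partial B$ cuts $U$ into an inner part
$I_x$, which contains $B$, and an outer part $O_x$.

Let $g$ be a metric on $N$ and let $\alpha$ be a closed $2$-form representing
$c_+$ or $c_-$. We use the same letters for their lifts to $U$. On the blocks
over $Z_+$ we take the canonical spin$^c$ structure of $X$. On the blocks over
$Z_-$ we take the canonical structure if $[\alpha]=c_+$ and its conjugate if
$[\alpha]=c_-$. On these blocks we also exchange the two half spinor bundles,
as the orientation is reversed; this does not change the determinant line
bundle. Since $H^2(S^3;\Z)=0$, the structures glue to a spin$^c$ structure on
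$U$, with spinor bundle $W=W^+\oplus W^-$.

The group $H_2(U;\Z)$ is the direct sum of the groups $H_2$ of the blocks.
Hence the first Chern class of the determinant line bundle is represented by
$\alpha$, and this bundle has a unitary connection with curvature
$-2\pi i\alpha$. We denote the associated Dirac operator on $U$ by $D$. As $U$
is simply connected, $H^2(U;\Z)$ has no torsion and flat line bundles on $U$
are trivial. It follows that
\begin{equation}\label{unique}
\parbox{0.8\textwidth}{a spin$^c$ structure with connection on $(U,g)$ is
determined up to isomorphism by the curvature of its determinant line bundle.}
\end{equation}

\begin{definition}
A Dirac operator $D$ is \emph{coercive} if there is a $\delta>0$ such that
$\|D\psi\|_2\geq\delta\|\psi\|_2$ for all smooth spinors $\psi$ with compact
support. It is \emph{coercive at infinity} if this holds for all such $\psi$
supported outside a fixed compact set.
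\end{definition}

The next lemma is the estimate of Gursky and LeBrun \cite{gurskylebrun},
carried out on $U$ and for each chirality separately.

\begin{lemma}\label{lem.coercive}
Assume that $\|\alpha^\pm\|_2^2\leq d$ and $Y(N,g)\geq\Lambda$. If
$Y(N,g)>\Lambda$, or if $\pi_1(N)$ is not amenable, then $D$ is coercive.
\end{lemma}

\begin{proof}
Put $V=4\sqrt2\,\pi|\alpha^+|$. This is a Lipschitz function on $N$ with
$\|V\|_2\leq\Lambda$. Hence
\begin{equation}\label{hoelder}
E_g(u)\geq Y(N,g)\|u\|_4^2\geq\Lambda\|u\|_4^2\geq\int_NVu^2\,dv_g
\end{equation}
for all $u$. So the lowest eigenvalue $\lambda$ of $L_g-V$ is non-negative, and
it is positive if $Y(N,g)>\Lambda$.

If $\lambda>0$, choose a smooth function $V'$ with $V<V'<V+\lambda$. The first
eigenfunction $u>0$ of $L_g-V'$ satisfies $L_gu>Vu$. If $\lambda=0$, let $u>0$
be the first eigenfunction of $L_g-V$. By \eqref{hoelder} it is a Yamabe
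minimizer, and therefore smooth. In both cases the metric $\tilde g=u^2g$
satisfies
$$f:=\tfrac14\Scal_{\tilde g}-\sqrt2\,\pi|\alpha^+|_{\tilde g}
=\tfrac14u^{-3}(L_gu-Vu)\geq0,$$
and $f>0$ if $\lambda>0$.

Let $\tilde D$ be the Dirac operator on $U$ for $\tilde g$ and the same
connection on the determinant line bundle. On $W^+$ the
Schr\"odinger--Lichnerowicz formula reads
$$\tilde D^2=\tilde\nabla^*\tilde\nabla+\tfrac14\Scal_{\tilde g}
-\pi i\,\alpha^+\cdot\,,$$
and the last term has the eigenvalues $\pm\sqrt2\,\pi|\alpha^+|_{\tilde g}$.
With Kato's inequality we get, for compactly supported sections $\psi$ of $W^+$,
$$\int_U|\tilde D\psi|^2\,dv_{\tilde g}\geq
\int_U\Big(\big|d|\psi|\big|^2+f|\psi|^2\Big)\,dv_{\tilde g}.$$
If $\lambda>0$, then $f$ has a positive lower bound, since $N$ is compact. If
$\pi_1(N)$ is not amenable, then the bottom of the spectrum of the Laplacian of
$(U,\tilde g)$ is positive, by a theorem of Brooks \cite{brooks}. In either
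case $\tilde D$ is coercive on $W^+$. By conformal covariance \cite{hitchin},
$$\tilde D(u^{-3/2}\psi)=u^{-5/2}D\psi.$$
As $u$ and $1/u$ are bounded, $D$ is coercive on $W^+$. The same argument with
$\alpha^-$, and with another conformal factor, shows that $D$ is coercive on
$W^-$. Since $D$ exchanges $W^+$ and $W^-$, the lemma follows.
\end{proof}

We now recall the relative index theorem
\cite{gromovlawson,anghel,bunke}. Let $P$ be a complete oriented Riemannian
$4$-manifold with a spin$^c$ structure and a connection. Its Dirac operator is
essentially self-adjoint. If it is coercive at infinity, then it is Fredholm,
and we write
$$\ind P=\dim\ker_{L^2}D|_{W^+}-\dim\ker_{L^2}D|_{W^-}.$$
For operators which are coercive at infinity, the following holds.
\begin{enumerate}
\item[(R1)] The index does not change if the metric and the connection are
modified on a compact set.
\item[(R2)] Let $P_1\cup Q_1$ and $P_2\cup Q_2$ be manifolds, each cut in two
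by a closed hypersurface. Assume that all the data are isomorphic near these
hypersurfaces, with the side $P_1$ corresponding to $P_2$. Then
$$\ind(P_1\cup Q_1)+\ind(P_2\cup Q_2)=\ind(P_1\cup Q_2)+\ind(P_2\cup Q_1).$$
\end{enumerate}

Assume that $D$ is coercive on $U$. Let $A\subset U$ be a union of blocks whose
boundary consists of finitely many spheres. We close $A$ by gluing a standard
$4$-ball to each of them. The spin$^c$ structure extends over the balls,
uniquely up to isomorphism, because $H^2(S^3;\Z)=H^1(S^3;\Z)=0$. We extend the
metric and the connection arbitrarily. The resulting Dirac operator is coercive
at infinity, and we denote its index by $\ind A$. By (R1) it does not depend on
the extensions. Suppose that one of the spheres between two blocks cuts $A$
into $A_1$ and $A_2$. We apply (R2) with $S^4$, cut along the equator, as the
second manifold. Since $\ind S^4=0$, this gives
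\begin{equation}\label{add}
\ind A=\ind A_1+\ind A_2.
\end{equation}

\begin{proposition}\label{prop.flux}
Assume that $D$ is coercive. Then the integers $\nu(x)=\ind O_x$,
$x\in\Sigma$, satisfy
$$\ind I_x=-\nu(x),\qquad \sum_{x\in\Sigma}\nu(x)=-1,\qquad
\nu(\gamma x)=\nu(x)\quad\text{for all }\gamma\in G.$$
\end{proposition}

\begin{proof}
By essential self-adjointness, the coercivity estimate extends to the domain of
$D$. So $D$ has no $L^2$-kernel, and $\ind U=0$. The first formula now follows
from \eqref{add}. Cutting successively along all the spheres $S_x$, we also get
$$0=\ind U=\ind B+\sum_{x\in\Sigma}\ind O_x.$$
Closing $B$ gives back $X$ with its canonical spin$^c$ structure. Hence
$\ind B=1$, which proves the second formula.

An element $\gamma\in G$ acts on $U$ as an orientation preserving isometry
which preserves $\alpha$. By \eqref{unique} it lifts to an automorphism of the
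spin$^c$ structure with its connection. It maps $O_x$ to $O_{\gamma x}$. On
$S_x$ it is a linear isometry, so it extends over the balls. This proves the
third formula.
\end{proof}

We can now determine the Yamabe invariant.

\begin{theorem}\label{thm.or}
Let $X$ be a closed K\"ahler--Einstein surface of positive scalar curvature,
and let $G$ be a finite group of holomorphic isometries satisfying {\rm(i)} and
{\rm(ii)}. Assume that the lengths of the $G$-orbits in $\Sigma$ have a common
divisor $p>1$. Then $N=Z_+\cup_\tau Z_-$ has Yamabe invariant
$$\sigma(N)=4\pi\sqrt{\frac{2\,c_1^2(X)}{|G|}},$$
and no conformal class on $N$ attains it.
\end{theorem}

\begin{proof}
We first check that $\pi_1(N)$ is not amenable. Every orbit in $\Sigma$ has at
least two points. Suppose that $|\Sigma|=2$. Then an element of $G$ exchanging
the two points has no fixed point in $X$. This contradicts the holomorphic
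Lefschetz formula, as $H^q(X,\mathcal O_X)=0$ for $q>0$. So $\pi_1(N)$ acts
properly and cocompactly on a tree of valence $|\Sigma|\geq3$, and it is not
amenable.

Now assume that $Y(N,g)\geq\Lambda$ for some metric $g$. Choose $\alpha$ as in
Lemma~\ref{lem.short}. By Lemma~\ref{lem.coercive} the operator $D$ is
coercive. The function $\nu$ of Proposition~\ref{prop.flux} is constant on
orbits, so $\sum_x\nu(x)$ is divisible by $p$. But this sum is $-1$, a
contradiction. Hence $Y(N,g)<\Lambda$ for all $g$, and Lemma~\ref{lem.lower}
completes the proof.
\end{proof}

\begin{corollary}\label{cor.or}
For every integer $j\geq1$ there is a closed oriented $4$-manifold $N_j$ with
$b^+=b^-=1$ and
$$\sigma(N_j)=4\pi\sqrt{2/j}.$$
\end{corollary}

\begin{proof}
Let $X=\CP^1\times\CP^1$ be the product of two equal round spheres, with affine
coordinates $(z,w)$. Then $c_1^2(X)=8$. Put $\zeta=e^{2\pi i/(4j)}$ and
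consider the holomorphic isometries
\begin{equation}\label{ab}
a(z,w)=(\zeta w,\zeta z),\qquad b(z,w)=(1/w,-1/z).
\end{equation}
The element $a$ has order $4j$, and one checks that
$$a^{2j}=b^2=\big((z,w)\mapsto(-z,-w)\big),\qquad ba=a^{2j-1}b.$$
As $a$ fixes $(0,0)$ and $b$ does not, they generate a group
$G=\{a^k,\,a^kb\}$ of order $8j$, in which $b^2$ is a central involution.
Condition (ii) holds because $a$ exchanges the two factors.

The elements which preserve the factors are
$$a^k(z,w)=(\zeta^kz,\zeta^kw)\quad(k\text{ even}),\qquad
a^kb(z,w)=(-\zeta^k/z,\zeta^k/w)\quad(k\text{ odd}).$$
Except for the identity, each of them has four fixed points. The remaining
elements are $a^k$ with $k$ odd and $a^kb$ with $k$ even. Their squares are
$a^{2k}\neq1$ and $b^2\neq1$, so they have at most four fixed points. Hence (i)
holds.

Suppose that some orbit has odd length. Then the stabilizer of one of its
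points contains a Sylow $2$-subgroup, and hence the central involution $b^2$.
But the fixed points of $b^2$ form the two orbits $\{(0,0),(\infty,\infty)\}$
and $\{(0,\infty),(\infty,0)\}$. So all orbits have even length.
Theorem~\ref{thm.or} applies to the double $N_j$ of $Z$, with $d=1/j$.
\end{proof}

\begin{remark}
A finite subgroup of $\pi_1(N)$ fixes a vertex of the tree, so the largest
order of such a subgroup is $|G|$. By analogy with spherical space forms one
might expect the value $\sigma(S^4)/\sqrt{|G|}$. Theorem~\ref{thm.or} shows
that $\sigma(N)$ is smaller by the factor $\sqrt{c_1^2(X)/12}$, although $N$
has signature zero.
\end{remark}

\section{The non-orientable case}

We keep $X$, $G$, $\Sigma$ and $Z$ as in Section~\ref{sec.or}. We now assume
that the orientation preserving isometry $\tau$ of $\partial Z$ is an
involution without fixed points. Identifying $y$ with $\tau(y)$ for all
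$y\in\partial Z$, we obtain a closed non-orientable manifold
$$M=Z/\tau.$$
Its orientation cover is $N=Z_+\cup_\tau Z_-$. The covering involution $\iota$
exchanges the two copies of $Z$ by the identity map. In particular
$\iota^*c_+=c_+$ and $\iota^*c_-=-c_-$.

We call two points $x,x'\in\Sigma$ \emph{equivalent} if the components $[S_x]$
and $[S_{x'}]$ of $\partial Z$ are equal or are exchanged by $\tau$. An
equivalence class consists of one orbit of $G$, or of two orbits of the same
length.

\begin{theorem}\label{thm.nonor}
Assume {\rm(i)} and {\rm(ii)}, and assume that the cardinalities of the
equivalence classes in $\Sigma$ have a common divisor $p>1$. Then
$$\sigma(M)=4\pi\sqrt{\frac{2\,c_1^2(X)}{|G|}},$$
and no conformal class on $M$ attains it.
\end{theorem}

Here $G$ may have fixed points, and it may even be trivial. The missing
symmetry is supplied by $\iota$.

\begin{proposition}\label{prop.iota}
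Let $g$ be an $\iota$-invariant metric on $N$, and let $\alpha$ be the harmonic
representative of $c_+$ or $c_-$. If $D$ is coercive, then the function $\nu$
of Proposition~\ref{prop.flux} is constant on equivalence classes.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm.nonor}]
Assume that $Y(M,g)\geq\Lambda$, and lift $g$ to $N$. We use an observation of
Aubin (see \cite{akutagawaneves}). Let $u>0$ be a Yamabe minimizer on $N$. The
function $v=\big(u^2+(u\circ\iota)^2\big)^{1/2}$ descends to $M$. It satisfies
$|dv|^2\leq|du|^2+|d(u\circ\iota)|^2$ and $v^4>u^4+(u\circ\iota)^4$. Taking the
integrals for $u$ over $N$ and those for $v$ over $M$, we get
$$Y(N,g)\|u\|_4^2=E_g(u)\geq E_g(v)\geq\Lambda\|v\|_4^2>\Lambda\|u\|_4^2.$$
So $Y(N,g)>\Lambda$. Choose $\alpha$ as in Lemma~\ref{lem.short}. Then $D$ is
coercive by Lemma~\ref{lem.coercive}. By Propositions~\ref{prop.flux}
and~\ref{prop.iota}, the sum $\sum_x\nu(x)=-1$ is divisible by $p$, a
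contradiction. Hence $Y(M,g)<\Lambda$ for all $g$.

For the lower bound we use the metrics $g_\ell$ from Lemma~\ref{lem.lower}. On
the neck $\partial Z\times[-\ell,\ell]$ the involution is given by
$\iota(y,t)=(\tau y,-t)$, so $g_\ell$ descends to $M$. The component of
$(\partial Z\times\R)/\iota$ determined by $x\in\Sigma$ is covered by
$S^3\times\R$. The degree is $|G_x|$ if $\tau$ moves $[S_x]$, and $2|G_x|$ if
$\tau$ preserves $[S_x]$. In the second case the orbit of $x$ is an equivalence
class, so it has at least two points. Thus the degree is always at most $|G|$.
The cylinder $S^3\times\R$ is conformal to an open subset of the round $S^4$.
Since $c_1^2(X)<12$, every $u\in C_c^\infty\big((\partial Z\times\R)/\iota\big)$
satisfies
\begin{equation}\label{neck}
E(u)\geq\frac{8\sqrt6\,\pi}{\sqrt{|G|}}\,\|u\|_4^2\geq\Lambda\|u\|_4^2.
\end{equation}
Choose smooth functions on $M$ with $\chi_1^2+\chi_2^2=1$ and
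$|d\chi_i|\leq C/\ell$, such that $\chi_1=1$ near $Z$ and $\chi_2=1$ near the
hypersurface $t=0$. For $u\in C^\infty(M)$, inequality \eqref{sob} applies to
$\chi_1u$ and \eqref{neck} applies to $\chi_2u$. So \eqref{ims} holds on $M$,
and $\sigma(M)\geq\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.iota}]
We already know that $\nu$ is constant on orbits. Let $\tau[S_x]=[S_{x'}]$.
Then $\iota$ maps the image of $S_{x'}$ in $N$ onto the image of $S_x$. Hence
$\iota$ has a lift $\gamma:U\to U$ with $\gamma(S_{x'})=S_x$. The block
$\gamma(B)$ is adjacent to $S_x$ and lies over $Z_-$, so it is contained in
$O_x$. It follows that
$$\gamma(I_{x'})=O_x.$$
The restriction of $\gamma$ to $S_{x'}$ is an isometry of round spheres, so it
extends over the balls used to define the indices.

The map $\gamma$ is an orientation reversing isometry of $(U,g)$. Since
$\alpha$ is harmonic, we have $\gamma^*\alpha=\pm\alpha$. The bundle
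$\gamma^*W$, with its two halves exchanged, is therefore the spinor bundle of a
spin$^c$ structure on $U$ whose determinant line bundle has curvature
$\mp2\pi i\alpha$. By \eqref{unique} it is isomorphic, with its connection, to
$W$ or to the conjugate of $W$. In dimension $4$ conjugation preserves the
chirality, and so it does not change the index. Exchanging the halves changes
the sign of the index. With Proposition~\ref{prop.flux} we conclude that
\[
\nu(x)=\ind O_x=-\ind I_{x'}=\nu(x').\qedhere
\]
\end{proof}

We write $S^1\tilde\times S^3$ for the non-orientable $S^3$-bundle over the
circle.

\begin{corollary}
\begin{enumerate}[\rm(a)]
\item For every $k\geq1$ we have
$$\sigma\big(\CP^2\,\#\,k(S^1\tilde\times S^3)\big)=12\sqrt2\,\pi.$$
\item For every integer $j\geq1$ there is a closed non-orientable $4$-manifold
$M_j$ with $\sigma(M_j)=8\pi/\sqrt j$.
\end{enumerate}
\end{corollary}

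\begin{proof}
(a) Take $X=\CP^2$ and $G=\{1\}$, so that $d=9$. Let $\Sigma$ consist of $2k$
points, and let $\tau$ exchange the boundary spheres in pairs. Each
identification attaches a non-orientable handle. All equivalence classes have
two elements, so Theorem~\ref{thm.nonor} applies.

(b) Take $X=\CP^1\times\CP^1$, and let $G$ be the cyclic group of order $4j$
generated by the map $a$ in \eqref{ab}. Then $d=2/j$. We saw in the proof of
Corollary~\ref{cor.or} that (i) and (ii) hold. We can take
$\Sigma=\{0,\infty\}^2$, which consists of the two fixed points $(0,0)$,
$(\infty,\infty)$ and the orbit $\{(0,\infty),(\infty,0)\}$.

In the coordinates $(z,w)$ at $(0,0)$ and $(1/z,1/w)$ at $(\infty,\infty)$, the
group $G$ acts as the same subgroup of $U(2)$. These coordinates therefore give
an orientation preserving isometry between the two corresponding components of
$\partial Z$. We use this isometry and its inverse to define $\tau$ on them. In
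the coordinates $(z,1/w)$ at $(0,\infty)$, the stabilizer is generated by
$\mathrm{diag}(\zeta^2,\zeta^{-2})$. The matrix
$\mathrm{diag}(\zeta,\zeta^{-1})$ generates a group which acts freely on $S^3$
and contains the stabilizer with index two. It induces an orientation
preserving involution without fixed points on the third component of
$\partial Z$, and this completes the definition of $\tau$. There are two
equivalence classes, each with two elements. Theorem~\ref{thm.nonor} gives
$\sigma(Z/\tau)=8\pi/\sqrt j$.
\end{proof}

\end{document}
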